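\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\newenvironment{subproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\triangle$}}{\end{proof}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}

\title[Multiplier rigidity for transcendental functions]
  {Real multipliers and multiplier rigidity\\
   for transcendental meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

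\begin{document}

\begin{abstract}
Let $f$ be a transcendental meromorphic function. We show that either the
Julia set of $f$ lies in a straight line, or all sufficiently large complex
numbers are approximated, with arbitrarily small relative error, by
multipliers of repelling cycles. This extends a theorem of Eremenko and van
Strien on rational maps with real multipliers.

We also prove that the marked length spectrum determines $f$ up to affine or
anti-affine conjugacy, that holomorphic families with constant multipliers are
trivial, and that the multipliers of $f$ never all lie in a discrete ring.
Nothing is assumed about the singular values, the poles or the growth of $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C\to\Ch$ be meromorphic. The \emph{multiplier} of a periodic point
$z$ of period $n$ is $\rho_f(z)=(f^n)'(z)$. For rational maps, four rigidity
theorems describe how special these numbers can be and how much they say
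about the map. If all repelling multipliers are real, then $f$ is a Latt\`es
map or its Julia set lies in a circle (Eremenko and van Strien \cite{EvS}).
If all multipliers are integers of a given imaginary quadratic field, then
$f$ is a power, Chebyshev or Latt\`es map (Ji and Xie \cite{JX}, answering a
question of Milnor \cite{Mil}). Outside these three classes, a conjugacy
between Julia sets that preserves the moduli of the multipliers is conformal
or anticonformal (Sullivan \cite{Sul}, Ji and Xie \cite{JX}). Finally,
flexible Latt\`es maps give the only nontrivial algebraic families with
constant multipliers (McMullen \cite{McM}).

It is not clear in advance that such results should hold for transcendental
functions. These depend on infinitely many parameters, and some rigidity is
indeed lost: given a non-real number field, there is a dense set of entire
functions all of whose multipliers lie in that field \cite{BGH}. As far as we
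know, all four statements have remained open for transcendental meromorphic
functions, and only the second has been proved for entire functions
\cite{BGHR}. In this article we establish all four.

\begin{thm}[Distribution of multipliers]\label{thm:dense}
Let $f:\C\to\Ch$ be a transcendental meromorphic function, and let $U$ be an
open set that intersects $J(f)$. Let $\Lambda(U)$ be the set of multipliers
of the repelling periodic points in $U$. Then exactly one of the following
holds.
\begin{enumerate}
\item $J(f)\cap\C$ lies in a straight line, and $\Lambda(U)\subset\R$.
\item For every $\eps>0$ there is $R>0$ such that, whenever $w\in\C$ and
  $|w|>R$, some $\rho\in\Lambda(U)$ satisfies $|\rho/w-1|<\eps$.
\end{enumerate}
\end{thm}

The first alternative occurs, for example, for the tangent.

\begin{cor}[Real multipliers and smooth curves]\label{cor:real}
With $f$ and $U$ as above, the following are equivalent.
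\begin{enumerate}
\item All repelling periodic points in $U$ have real multipliers.
\item $J(f)\cap V$ lies in a $C^1$ arc for some open set $V$ that intersects
  $J(f)$.
\item $J(f)\cap\C$ lies in a straight line.
\end{enumerate}
None of these can hold if $f$ is entire.
\end{cor}

\begin{remark}
For rational maps, the passage from a smooth curve to a circle is due to
Bergweiler and Eremenko \cite{BE} and to Eremenko and van Strien \cite{EvS}.
The last statement of the corollary shows that the entire functions of
\cite{BGH} have no transcendental counterparts over real number fields, even
if only the multipliers are prescribed.
\end{remark}

By a \emph{conjugacy} between the Julia sets of $f$ and $g$ we mean a
homeomorphism $h:J(f)\to J(g)$ with $h(\infty)=\infty$ and $h\circ f=g\circ h$
on $J(f)\cap\C$.

\begin{thm}[Marked length spectrum rigidity]\label{thm:marked}
Let $h$ be a conjugacy between the Julia sets of two transcendental
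meromorphic functions $f$ and $g$. Suppose that there are $\alpha>0$ and an
open set $U$ intersecting $J(f)$ such that
\[ |\rho_g(h(z))|=|\rho_f(z)|^{\alpha}
   \quad\text{for all periodic points } z\in U\cap J(f). \]
Then $\alpha=1$, and $h$ is the restriction of a map $z\mapsto Az+B$ or
$z\mapsto A\bar z+B$ that conjugates $f$ and $g$ on all of $\C$.
\end{thm}

\begin{remark}
The hypothesis holds with $\alpha=1$ if $h$ is bi-Lipschitz on $U\cap J(f)$:
compare the rates at which a backward orbit in the Julia set and its image
approach a repelling point. Rigidity of locally bi-Lipschitz conjugacies was
proved by Skorulski and Urba\'nski \cite{SU} for \emph{tame} functions, whose
postsingular set does not contain the Julia set.
\end{remark}

A family $(f_t)_{t\in\D}$ of meromorphic functions is \emph{holomorphic} if
$(t,z)\mapsto f_t(z)$ is a holomorphic map $\D\times\C\to\Ch$. A repelling
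periodic point of one member persists for nearby parameters, and its
multiplier depends holomorphically on $t$. The family is \emph{isospectral} if
all these locally defined functions are constant. This is the case, for
instance, if the set of moduli of repelling multipliers of $f_t$, which is
countable, does not depend on $t$.

\begin{thm}[Isospectral families]\label{thm:families}
In an isospectral holomorphic family of transcendental meromorphic functions,
any two members are affinely conjugate.
\end{thm}

\begin{thm}[Integer multipliers]\label{thm:integers}
Let $f$, $U$ and $\Lambda(U)$ be as in Theorem~\ref{thm:dense}. Then
$\Lambda(U)$ is not contained in any discrete subring of $\C$.
\end{thm}

Our strategy comes from the work of Rempe and van Strien \cite{RvS} on
invariant line fields. They magnify a line field by univalent iterates until
it becomes exactly flat, use Nevanlinna's theorem on branched values to see
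that the flat structure reaches almost every point, and conclude that the
function is rational. We apply the same steps to the affine structure given
by a linearizing coordinate at a repelling point. Since we magnify at periodic
points rather than at density points, no hypothesis of positive measure is
needed. The outcome, Theorem~\ref{thm:nosymmetry}, is that a Poincar\'e
function of a transcendental map has no affine symmetry. Rational maps with
periodic Poincar\'e functions were classified by Ritt \cite{Ritt}, and the
entire case is treated in \cite{BGHR}.

The second ingredient is a passage from local to global conjugacies, for which
\cite{BuE} is the rational model. When $f$ has poles, its Poincar\'e functions
usually have essential singularities in the finite plane, so the
value-distribution arguments of \cite{BE,EvS} are not available. We replace
them by a length--area argument in the spirit of the Gross star theorem.

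The use of periodic orbits that shadow a homoclinic orbit is taken from
\cite{EvS,JX}, and the differential equation in the proof of
Theorem~\ref{thm:integers} from \cite{BGHR}. We should also mention that Mayer
and Rempe \cite{MR} extended the line field theorem of \cite{RvS} to other
invariant differentials, including continuous ones. Without expansion on the
Julia set, however, a condition on multipliers does not obviously produce such
a differential. For hyperbolic rational maps, much finer results on the
distribution of multipliers are due to Oh and Winter \cite{OW}.

\subsection*{Structure of the article}
Section~\ref{sec:poincare} collects facts about unbranched preimages and
Poincar\'e functions. In Section~\ref{sec:symmetries} we rule out affine
symmetries, and in Section~\ref{sec:homoclinic} we translate this into
information about multipliers. Section~\ref{sec:global}, whose main result
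involves no dynamics, contains the length--area argument. The theorems above
are proved in Section~\ref{sec:proofs}.

\subsection*{Basic notation}
From now on, $f:\C\to\Ch$ is a transcendental meromorphic function (possibly
entire), and $J=J(f)\subset\Ch$ is its Julia set. Recall from \cite{Ber} that
$J$ is perfect and contains $\infty$, that $z\in\C$ belongs to $J$ if and only
if $f(z)$ does, and that repelling periodic points are dense in $J$. By a
theorem of Stallard \cite{Sta}, $J$ has positive Hausdorff dimension. Hence
$J\cap\C$ contains a compact set of positive logarithmic capacity.

Let $S_j$ be the set of $z\in\Ch$ with $f^i(z)=\infty$ for some $0\le i<j$.
This is a compact countable subset of $J$, and $f^j$ is meromorphic on its
complement. Removing a relatively closed countable set from a domain leaves a
domain, so the identity theorem applies there; we use this without comment.
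We also use the following elementary fact.
\begin{itemize}
\item[($*$)] If $\theta_1,\dots,\theta_r$ are distinct numbers of modulus one
and $\sum_i b_i\theta_i^m\to0$ as $m\to\infty$, then all $b_i$ vanish.
\end{itemize}
The symbol $\triangle$ ends the proof of a claim within a longer proof.

\section{Poincar\'e functions}\label{sec:poincare}

We need the following classical results of Nevanlinna theory; see
\cite{Bloch} or \cite[Theorem 5.1]{RvS}.

\begin{thm}[Branched values]\label{thm:nevanlinna}
Let $a_1,\dots,a_5\in\Ch$ be distinct.
\begin{enumerate}
\item Some $a_i$ has infinitely many simple preimages under $f$.
\item The meromorphic functions on a given domain under which no $a_i$ has a
  simple preimage form a normal family.
\end{enumerate}
\end{thm}

For $a\in\Ch$ and $j\ge1$, let $A_j(a)$ be the set of points $w\notin S_j$
such that $f^j(w)=a$ and $f^j$ is injective near $w$. We call $a$
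\emph{ordinary} if $A_1(a)$ is infinite. Thus all but at most four points are
ordinary. The next lemma is a variant of \cite[Lemma 5.2]{RvS} in which the
order of the preimages is controlled.

\begin{lem}[Unbranched preimages]\label{lem:preimages}
Let $a$ be ordinary. Then every $A_j(a)$ is unbounded. Moreover, if $n\ge1$
and $V$ is an open set that intersects $J$, then $V$ intersects $A_{nk}(a)$
for some $k\ge1$.
\end{lem}

\begin{proof}
The set $A_1(a)$ is infinite and has no finite accumulation point. It contains
an ordinary point $b$, and $A_{j+1}(a)\supset A_j(b)$. The first statement
follows by induction.

Suppose that $f^j(z_0)=\infty$ for some $z_0\in V$ and $j\ge0$, and choose $k$
with $nk>j$. Then $f^j$ maps a small punctured neighborhood of $z_0$, locally
injectively, onto a punctured neighborhood of $\infty$. The latter intersects
$A_{nk-j}(a)$, so $V$ intersects $A_{nk}(a)$. If there is no such $z_0$, then
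all $f^{nk}$ are holomorphic in $V$. They do not form a normal family, since
$V$ contains a repelling periodic point. Now apply
Theorem~\ref{thm:nevanlinna}(2) to five points of $A_n(a)$.
\end{proof}

Let $p$ be a repelling periodic point of period $n$ and multiplier $\lambda$,
and put $F=f^n$. By K{\oe}nigs' theorem, there are a disk $\Delta$ centered at
$0$ and a univalent map $\Phi:\Delta\to\C$ with $\Phi(0)=p$ and
$\Phi(\lambda\zeta)=F(\Phi(\zeta))$ on $\lambda^{-1}\Delta$. It is unique up to
a linear change of $\zeta$. Let $\Omega$ be the set of $\zeta\in\C$ such that
$\Phi(\lambda^{-k}\zeta)\notin S_{nk}$ for one, and hence every, $k$ with
$\lambda^{-k}\zeta\in\Delta$. The formula
$\Phi(\zeta)=F^k(\Phi(\lambda^{-k}\zeta))$ extends $\Phi$ to a meromorphic
function on $\Omega$, the \emph{Poincar\'e function} of $p$. The set
$\C\setminus\Omega$ is closed and countable. For $k\ge1$, we have
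$\lambda^k\zeta\in\Omega$ if and only if $\zeta\in\Omega$ and
$\Phi(\zeta)\notin S_{nk}$, and in this case
\begin{equation}\label{eqn:poincare}
  \Phi(\lambda^k\zeta)=F^k(\Phi(\zeta)).
\end{equation}
We also define
\[ \wt J=\bigcup_{k\ge0}\lambda^k\,(\Phi|_\Delta)^{-1}(J). \]
This set is closed in $\C$ and has no isolated points. It satisfies
$\lambda\wt J=\wt J$, contains $\C\setminus\Omega$, and
$\wt J\cap\Omega=\Phi^{-1}(J)$.

\begin{lem}[Range and domain]\label{lem:range}
The function $\Phi$ omits at most four values. It does not extend
meromorphically to a neighborhood of any point of $\C\setminus\Omega$.
\end{lem}

\begin{proof}
Let $a$ be ordinary. By Lemma~\ref{lem:preimages}, $\Phi(\Delta)$ intersects
some $A_{nk}(a)$, so $a\in\Phi(\Omega)$ by \eqref{eqn:poincare}. Since every
$A_j(a)$ is unbounded, $F^k$ takes the value $a$ infinitely often near each
point of $S_{nk}$. So $\Phi$ does the same near each point of
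$\C\setminus\Omega$.
\end{proof}

\section{Affine symmetries}\label{sec:symmetries}

Let $\Gamma$ be the group of maps $\gamma(\zeta)=u\zeta+v$, $u\neq0$, such that
$\Phi\circ\gamma=\Phi$ on some nonempty open set. By the identity theorem and
Lemma~\ref{lem:range}, such a map preserves $\Omega$, and the identity holds
on all of $\Omega$.

\begin{thm}[No affine symmetries]\label{thm:nosymmetry}
The group $\Gamma$ is trivial.
\end{thm}

\begin{proof}
Suppose not. Let $L$ be the group of periods of $\Phi$; it is discrete because
$\Phi$ is injective near $0$. For the same reason, a nontrivial element
$\zeta\mapsto u\zeta+v$ of $\Gamma$ has $v\ne0$. By \eqref{eqn:poincare}, the
map $\zeta\mapsto u\zeta+\lambda v$ also belongs to $\Gamma$. Hence
$(\lambda-1)v\in L$, and so $L\neq\{0\}$. The same argument shows that
$\lambda L\subset L$. Since $L$ is normal in $\Gamma$, we have $uL=L$, which
leaves only finitely many possibilities for $u$. Therefore the orbit
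$\Gamma(0)$ is a finite union of cosets of $L$.

\begin{claim}
$\Phi^{-1}(p)=\Gamma(0)$.
\end{claim}

\begin{subproof}
Let $\omega\in\Omega$ with $\Phi(\omega)=p$. Fix $\tau\in L\setminus\{0\}$ and
put $\zeta_k=\tau/(\lambda^k-1)$. These points are nonzero and tend to $0$.
As $\Phi$ is open, for large $k$ there are points $\omega_k\to\omega$ with
$\Phi(\omega_k)=\Phi(\zeta_k)$. They differ from $\omega$, so we may assume
that $\Phi'(\omega_k)\neq0$.

Fix such a $k$. Let $c$ be the univalent map near $\zeta_k$ with
$c(\zeta_k)=\omega_k$ and $\Phi\circ c=\Phi$. We magnify $c$ by setting
$\eta=\lambda^k$ and
\[ c_j(\zeta)=\eta^j\,c(\zeta_k+\eta^{-j}\zeta). \]
These maps are univalent on disks that exhaust $\C$, and
$c_j(\zeta)-c_j(0)\to c'(\zeta_k)\zeta$ locally uniformly. Note that
$\eta^j\zeta_k-\zeta_k=(1+\eta+\dots+\eta^{j-1})\tau\in L$. So
\eqref{eqn:poincare} gives
\[ \Phi(c_j(\zeta))=F^{kj}\bigl(\Phi(\zeta_k+\eta^{-j}\zeta)\bigr)
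   =\Phi(\eta^j\zeta_k+\zeta)=\Phi(\zeta_k+\zeta), \]
where all terms are defined as soon as one of them is. The maps
$t_j(\zeta)=c_j^{-1}(c_j(\zeta)+\tau)$ converge locally uniformly to
$\zeta\mapsto\zeta+\tau/c'(\zeta_k)$. Since $\tau$ is a period,
$\Phi(\zeta_k+t_j(\zeta))=\Phi(\zeta_k+\zeta)$. Letting $j\to\infty$, we see
that $\tau/c'(\zeta_k)$ is also a period. That is,
\[ \tau\,\frac{\Phi'(\omega_k)}{\Phi'(\zeta_k)}\in L\setminus\{0\}. \]

As $k\to\infty$, these numbers converge to $\tau\Phi'(\omega)/\Phi'(0)$. Since
$L$ is discrete, they are eventually constant and $\Phi'(\omega)\ne0$. Hence
there is a univalent map $\gamma$ near $0$ with $\gamma(0)=\omega$ and
$\Phi\circ\gamma=\Phi$. For large $k$ we have $\gamma(\zeta_k)=\omega_k$, so
$\gamma'(\zeta_k)$ does not depend on $k$. Thus $\gamma'$ is constant and
$\gamma\in\Gamma$. The reverse inclusion is clear.
\end{subproof}

Let $m\geq1$. If $\zeta\in\Omega$ and $F^m(\Phi(\zeta))=p$, then
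$\zeta\in\lambda^{-m}\Gamma(0)$ by the claim. This set is a finite union of
cosets of $L$, because $L$ has finite index in $\lambda^{-m}L$. As $\Phi$ omits
only finitely many values, $F^{-m}(p)$ is finite for every $m$.

On the other hand, $F^{-m}(p)$ contains the points $\Phi(\lambda^{-j}\tau)$,
$0\le j\le m$, which are distinct for large $j$. So if $m$ is large, then
$F^{-m}(p)$ contains an ordinary point, and $F^{-m-1}(p)$ is infinite by
Lemma~\ref{lem:preimages}. This is a contradiction.
\end{proof}

\section{Homoclinic points}\label{sec:homoclinic}

\begin{defn}[Homoclinic points]
Let $X$ be the set of $\omega\in\Omega\setminus\{0\}$ with $\Phi(\omega)=p$ and
$\Phi'(\omega)\neq0$. For $\omega\in X$, let $c_\omega$ be the univalent map
near $0$ with $c_\omega(0)=\omega$ and $\Phi\circ c_\omega=\Phi$. We write
\[ \kappa(\omega)=c_\omega'(0)\qquad\text{and}\qquad
   a(\omega)=c_\omega''(0)/c_\omega'(0). \]
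\end{defn}

Observe that $\lambda X\subset X\subset\wt J$, and that $c_\omega$ maps the
points of $\wt J$ near $0$ into $\wt J$. By Theorem~\ref{thm:nosymmetry},
\emph{no $c_\omega$ is affine}.

\begin{lem}[Density]\label{lem:density}
If $p$ is ordinary, then $X\neq\emptyset$. If $X\ne\emptyset$, then
$\bigcup_k A_{nk}(p)$ is dense in $J$, and $\bigcup_{m\ge0}\lambda^{-m}X$ is
dense in $\wt J$.
\end{lem}

\begin{proof}
If $\zeta\in\Delta\setminus\{0\}$ and $\Phi(\zeta)\in A_{nk}(p)$, then
$\lambda^k\zeta\in X$. So the first statement follows from
Lemma~\ref{lem:preimages}, applied to $V=\Phi(\Delta)\setminus\{p\}$. If
$\omega\in X$, then the points $\Phi(\lambda^{-m}\omega)\in A_{nm}(p)$ are
distinct for large $m$, so one of them is ordinary. By
Lemma~\ref{lem:preimages}, $\bigcup_k A_{nk}(p)$ is dense in $J$. Hence
$\bigcup_m\lambda^{-m}X$ is dense in $\wt J\cap\Delta$. Both this union and
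$\wt J$ are invariant under multiplication by $\lambda$, which completes the
proof.
\end{proof}

The numbers $\kappa(\omega)$ can be read off from multipliers.

\begin{lem}[Shadowing cycles]\label{lem:cycles}
Let $\omega\in X$. For large $m$, the map $\lambda^{-m}c_\omega$ has a unique
fixed point $\zeta_m$ in a fixed small disk around $0$. The points
$z_m=\Phi(\zeta_m)$ tend to $p$. For large $m$, the point $z_m$ is repelling of
period $nm$, and
\begin{equation}\label{eqn:multiplier}
 \rho_f(z_m)=\frac{\lambda^m}{c_\omega'(\zeta_m)}
   =(1+o(1))\,\frac{\lambda^m}{\kappa(\omega)}.
\end{equation}
\end{lem}

\begin{proof}
For large $m$, the map $\lambda^{-m}c_\omega$ is a contraction of the disk, and
$\zeta_m\sim\lambda^{-m}\omega$. By \eqref{eqn:poincare},
$F^m\circ\Phi\circ(\lambda^{-m}c_\omega)=\Phi$. Hence $F^m(z_m)=z_m$ and
$(F^m)'(z_m)=\lambda^m/c_\omega'(\zeta_m)$.

It remains to find the period. Let $0<j\le nm/2$, and write $j=nk+r$ with
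$0\le r<n$. Then $f^j(z_m)=f^r(\Phi(\lambda^k\zeta_m))$, and
$|\lambda^k\zeta_m|\le|\lambda|^{m/2}|\zeta_m|\to0$. If $r\ne0$, then this
point is close to $f^r(p)\neq p$. If $r=0$, then it differs from $z_m$ because
$\Phi$ is injective on $\Delta$. So the period exceeds $nm/2$, and therefore
equals $nm$.
\end{proof}

Homoclinic points can be concatenated. Let $\omega_0,\omega\in X$ and let $m$
be large. By \eqref{eqn:poincare}, the map
\begin{equation}\label{eqn:concat}
 c(\zeta)=\lambda^m\,c_{\omega_0}\bigl(\lambda^{-m}c_\omega(\zeta)\bigr)
\end{equation}
satisfies $\Phi\circ c=\Phi$ on a disk around $0$ that does not depend on $m$.
Hence $c(0)$ belongs to $X$. We denote this point by $\omega_0*_m\omega$; its
associated map is $c$. As
$c'(0)=c_{\omega_0}'(\lambda^{-m}\omega)\kappa(\omega)$, we obtain
\begin{equation}\label{eqn:key}
 \log\frac{\kappa(\omega_0*_m\omega)}{\kappa(\omega_0)\kappa(\omega)}
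   =a(\omega_0)\,\omega\,\lambda^{-m}+O(|\lambda|^{-2m})
   \qquad(m\to\infty),
\end{equation}
with the principal branch of the logarithm. Thus the multipliers determine the
\emph{position} of $\omega$, provided that $a(\omega_0)\ne0$.

\begin{lem}[Nonlinearity]\label{lem:nonlinear}
If $X\neq\emptyset$, then there is $\omega_0\in X$ with $a(\omega_0)\ne0$.
\end{lem}

\begin{proof}
Let $\omega\in X$, and suppose that $a(\omega)=0$. By \eqref{eqn:concat},
\[ a(\omega*_m\omega)=\lambda^{-m}\kappa(\omega)\,
   \frac{c_\omega''(\lambda^{-m}\omega)}{c_\omega'(\lambda^{-m}\omega)}. \]
Since $c_\omega$ is not affine, this is nonzero for large $m$.
\end{proof}

\begin{lem}[The degenerate case]\label{lem:degenerate}
Let $a=a(\omega_0)\ne0$, $\theta=|\lambda|/\lambda$ and
$s\in\C\setminus\{0\}$. Suppose that $\re(sa\omega\theta^m)\to0$ as
$m\to\infty$, for every $\omega\in X$. Then $\wt J$ lies in a line through the
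origin, and $s\notin\R$.
\end{lem}

\begin{proof}
By ($*$), we have $\theta=\bar\theta$ and $\re(sa\omega)=0$ for all
$\omega\in X$. So $\lambda$ is real, and $\wt J$ lies in a line through $0$ by
Lemma~\ref{lem:density}. A linear change of $\zeta$ does not affect the
products $a\omega$, so we may assume that this line is $\R$. Then
$c_{\omega_0}$ is real at a sequence of real points tending to $0$, and hence
$a$ is real. Thus $a\omega\in\R\setminus\{0\}$, and $\re s=0$.
\end{proof}

\section{From the Julia set to the sphere}\label{sec:global}

We will obtain relations between Poincar\'e functions that hold only near
preimages of the Julia set. The following result extends them everywhere.

\begin{prop}[Factorization]\label{prop:factor}
Let $\Omega\subset\C$ be the complement of a closed countable set, and let
$\Phi,\Psi:\Omega\to\Ch$ be nonconstant meromorphic functions. Let
$E\subset\C$ be a compact set of positive logarithmic capacity. Suppose that
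\begin{equation}\label{eqn:compatible}
 \Psi\circ\phi_1=\Psi\circ\phi_2
\end{equation}
whenever $\phi_1,\phi_2$ are branches of $\Phi^{-1}$ on a disk in $\C$ that
intersects $E$. Then $\Psi=M\circ\Phi$, where $M$ is meromorphic on
$\Phi(\Omega)$.

Suppose in addition that the same hypothesis holds with $\Phi$ and $\Psi$
interchanged (for a possibly different set $E$), and that $\Phi$ omits at most
countably many values. Then $M$ is a M\"obius transformation.
\end{prop}

\begin{proof}
Let $\Omega'$ be the set of points of $\Omega$ at which $\Phi$ is locally
injective. Then $K=\Ch\setminus\Omega'$ is compact and countable. For
$b\in K\cap\C$, consider the function that equals
$1/(|\zeta-b|\log(1/|\zeta-b|))$ for $|\zeta-b|<1/2$ and vanishes elsewhere.
For $b=\infty$, use $1/(|\zeta|\log|\zeta|)$ on $|\zeta|>2$. These functions
are square integrable. A sum of them with suitable positive weights is a Borel
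function $\sigma\in L^2(\C)$ that has infinite integral along every locally
rectifiable path in $\Omega'$ converging to a point of $K$. For $w\in\C$, put
\[ \sigma_*(w)=\Biggl(\,\sum_{\zeta\in\Omega',\ \Phi(\zeta)=w}
   \frac{\sigma(\zeta)^2}{|\Phi'(\zeta)|^2}\Biggr)^{1/2}. \]
By a change of variables, $\sigma_*\in L^2(\C)$.

\begin{claim}
Every disk $D\subset\C$ contains a point $w$ for which there is $y\in E$ with
$\int_{[w,y]}\sigma_*\,ds<\infty$. Every branch of $\Phi^{-1}$ at $w$ can be
continued along such a segment $[w,y]$, including its endpoint, with values in
$\Omega'$.
\end{claim}

\begin{subproof}
Let $\nu$ be a probability measure on $E$ with finite logarithmic energy. Let
$R$ exceed the diameter of $D\cup E$, and let $B$ be the $R$-neighborhood of
$E$. Using polar coordinates around $y$, we get
\[ \int_E\int_D\int_{[w,y]}\sigma_*\,ds\,dA(w)\,d\nu(y)
   \le\frac{R^2}{2}\int_B\sigma_*(x)\int_E\frac{d\nu(y)}{|x-y|}\,dA(x). \]
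The inner integral on the right belongs to $L^2(B)$ as a function of $x$,
because
\[ \int_B\frac{dA(x)}{|x-y|\,|x-y'|}\le C\Bigl(1+\log^+\frac1{|y-y'|}\Bigr). \]
So the right-hand side is finite, which proves the first statement.

Suppose that a maximal lift of $[w,y]$ under $\Phi|_{\Omega'}$ is defined only
on a half-open subsegment. Since $\Phi|_{\Omega'}$ is a local homeomorphism,
the lift has no limit point in $\Omega'$ at the open end. Its cluster set there
is a connected subset of $K$, hence a single point. So $\sigma$ has infinite
integral along the lift. But this integral is at most
$\int_{[w,y]}\sigma_*\,ds$, a contradiction.
\end{subproof}

Now let $\phi_1,\phi_2$ be branches of $\Phi^{-1}$ on an arbitrary disk
$D\subset\C$, and continue both along a segment given by the claim. At the
endpoint $y$, the continuations satisfy \eqref{eqn:compatible}. By the
identity theorem, \eqref{eqn:compatible} holds on $D$. Hence
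\[ \Phi(\zeta_1)=\Phi(\zeta_2)\quad\Longrightarrow\quad
   \Psi(\zeta_1)=\Psi(\zeta_2) \]
when $\zeta_1,\zeta_2\in\Omega'$ and the common value of $\Phi$ is finite.
Since $\Phi$ is open, any pair in $\Omega$ with $\Phi(\zeta_1)=\Phi(\zeta_2)$
is a limit of such pairs, so the implication holds throughout $\Omega$. Thus
$\Psi=M\circ\Phi$ for a function $M$ on $\Phi(\Omega)$. As $\Phi$ is locally a
power map, $M$ is meromorphic.

Under the additional hypotheses, $M$ is injective on the complement of a
compact countable set. The set of points to which $M$ does not extend is
compact and countable. If it were nonempty, it would have an isolated point.
But an injective function has no isolated essential singularity. So $M$
extends to the sphere, and is a M\"obius transformation.
\end{proof}

\begin{cor}[Extending conjugacies]\label{cor:extend}
Let $h$ be a conjugacy between the Julia sets of transcendental meromorphic
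functions $f$ and $g$. Let $\Phi$ and $\Psi$ be Poincar\'e functions of $f$
and $g$ with the same domain $\Omega$. Suppose that
$\Phi^{-1}(J(f))=\Psi^{-1}(J(g))$, and that $\Psi=h\circ\Phi$ on this set. Then
$h$ is the restriction of an affine map $M$, and $M\circ f=g\circ M$.
\end{cor}

\begin{proof}
If $\phi$ is a branch of $\Phi^{-1}$ on a disk $D$ that intersects $J(f)$, then
$\Psi\circ\phi=h$ on $D\cap J(f)$. As $J(f)$ is perfect,
\eqref{eqn:compatible} follows. The same holds with $\Phi$ and $\Psi$
interchanged. By Proposition~\ref{prop:factor} and Lemma~\ref{lem:range},
$\Psi=M\circ\Phi$ for a M\"obius transformation $M$. So $h=M$ at all but
finitely many points of $J(f)$, and hence on $J(f)$. In particular,
$M(\infty)=\infty$. Finally, $M\circ f=g\circ M$ on $J(f)\cap\C$, and therefore
on $\C$.
\end{proof}

\begin{cor}[Straight Julia sets]\label{cor:line}
If $\wt J$ lies in a line through the origin, then $J\cap\C$ lies in a straight
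line.
\end{cor}

\begin{proof}
We may assume that $\wt J\subset\R$, so that $\Omega$ is symmetric with respect
to $\R$. Apply Corollary~\ref{cor:extend} to $g(z)=\overline{f(\bar z)}$,
$h(z)=\bar z$ and $\Psi(\zeta)=\overline{\Phi(\bar\zeta)}$. We find
$A,B\in\C$ such that $\bar z=Az+B$ on $J\cap\C$. The solutions of this equation
form a proper real affine subspace of $\C$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
If $J\cap\C$ lies in a line, then all repelling multipliers are real, because
$J$ is perfect and invariant. In this case (2) fails. So suppose that
$J\cap\C$ does not lie in a line. Choose an ordinary repelling periodic point
$p\in U$, and let $\omega_0$ be as in Lemma~\ref{lem:nonlinear}.

Let $H$ be the closure of the image of $\kappa(X)$ in the compact group
$\C^*/\lambda^{\Z}$. By \eqref{eqn:key}, which holds for any two points of $X$,
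the set $H$ is closed under multiplication. A nonempty closed subsemigroup of
a compact group is a subgroup.

\begin{claim}
$H=\C^*/\lambda^{\Z}$.
\end{claim}

\begin{subproof}
Otherwise, some nontrivial continuous character $\chi$ of $\C^*$ equals $1$ on
$\kappa(X)$. We can write $\chi(e^w)=\exp(i\re(sw))$ with $s\ne0$. Let
$\omega\in X$, and let $w_m$ be the left-hand side of \eqref{eqn:key}. Then
$\re(sw_m)\in2\pi\Z$ and $w_m\to0$, so $\re(sw_m)=0$ for large $m$. Multiplying
by $|\lambda|^m$, we see that $\re(sa(\omega_0)\omega\theta^m)\to0$. By
Lemma~\ref{lem:degenerate} and Corollary~\ref{cor:line}, $J\cap\C$ lies in a
line, contrary to our assumption.
\end{subproof}

Let $\eps>0$. By the claim and compactness, there are
$\omega_1,\dots,\omega_N\in X$ such that every $w\in\C^*$ satisfies
\[ \left|\frac{\lambda^m}{\kappa(\omega_j)\,w}-1\right|<\frac{\eps}{2} \]
for some $j$ and some $m\in\Z$. We may assume that $\eps<1$, so that
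$m\to+\infty$ as $|w|\to\infty$. Now (2) follows from Lemma~\ref{lem:cycles}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
By Theorem~\ref{thm:dense}, (1) and (3) are equivalent for every choice of $U$.
Clearly (3) implies (2). Assume (2), and let $p\in V$ be a repelling periodic
point. For $\zeta\in\wt J\setminus\{0\}$, the points $\Phi(\lambda^{-m}\zeta)$
tend to $p$ within the arc. So the arguments of $\lambda^{-m}\zeta$ converge
modulo $\pi$, and $\lambda$ is real. Thus (1) holds with $V$ in place of $U$.

The Julia set of a transcendental entire function contains a nondegenerate
continuum \cite{Baker}. It contains no isolated Jordan arc, that is, no arc
near whose interior points there are no other points of the Julia set
(T\"opfer; see \cite{Ber}). So it cannot lie in a line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marked}]
The hypothesis is symmetric: it also holds for $h^{-1}$, with exponent
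$1/\alpha$. Let $p\in U$ be an ordinary repelling periodic point of $f$. Then
$q=h(p)$ has the same period, and its multiplier $\mu$ satisfies
$|\mu|=|\lambda|^\alpha$. Let $\Psi$ be the Poincar\'e function of $q$. We use
subscripts $f$ and $g$ for the objects associated with $\Phi$ and $\Psi$.

Near $0$, the map $\wt h=\Psi^{-1}\circ h\circ\Phi$ is defined on $\wt J_f$ and
satisfies $\wt h(\lambda\zeta)=\mu\wt h(\zeta)$. This equation extends it to a
homeomorphism $\wt h:\wt J_f\to\wt J_g$. Since $h$ matches the sets $S_j$ of
the two functions, $\wt h$ maps $\wt J_f\cap\Omega_f$ onto
$\wt J_g\cap\Omega_g$, and $\Psi\circ\wt h=h\circ\Phi$ there.

\begin{claim}
Let $\omega\in X_f$ and $\omega'=\wt h(\omega)$. Then $\omega'\in X_g$, we have
$\wt h\circ c_\omega=c_{\omega'}\circ\wt h$ on $\wt J_f$ near $0$, and
$|\kappa_g(\omega')|=|\kappa_f(\omega)|^\alpha$.
\end{claim}

\begin{subproof}
We have $\omega'\neq0$ and $\Psi(\omega')=q$. Since $\Phi$ is injective near
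$\omega$, the function $\Psi$ is injective on $\Psi^{-1}(J(g))$ near $\omega'$.
As $q$ is not isolated in $J(g)$, this implies that $\Psi'(\omega')\ne0$. The
second statement holds because both sides are close to $\omega'$ and have the
same image under $\Psi$. It follows that $h$ maps the periodic points that
Lemma~\ref{lem:cycles} associates with $\omega$ to those associated with
$\omega'$. These points eventually lie in $U$, so the last statement follows
from \eqref{eqn:multiplier}.
\end{subproof}

Choose $\omega_0\in X_f$ with $a=a_f(\omega_0)\ne0$, and put
$b=a_g(\omega_0')$. By the claim and \eqref{eqn:concat},
$\wt h(\omega_0*_m\omega)=\omega_0'*_m\omega'$ for large $m$. Taking real parts
in \eqref{eqn:key} for $f$ and for $g$, we find that
\begin{equation}\label{eqn:compare}
 \alpha\re(a\omega\lambda^{-m})+O(|\lambda|^{-2m})
   =\re(b\omega'\mu^{-m})+O(|\mu|^{-2m})
\end{equation}
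for every $\omega\in X_f$. Put $\theta=|\lambda|/\lambda$ and
$\vartheta=|\mu|/\mu$.

If $\alpha>1$, then $|\mu|>|\lambda|$, and \eqref{eqn:compare} shows that
$\re(a\omega\theta^m)\to0$. This contradicts Lemma~\ref{lem:degenerate} with
$s=1$. By symmetry, $\alpha<1$ is also impossible. So $\alpha=1$, and
\begin{equation}\label{eqn:compare2}
 \re(a\omega\theta^m)-\re(b\omega'\vartheta^m)\to0
 \qquad\text{for all }\omega\in X_f.
\end{equation}
Using the symmetry once more, it suffices to consider two cases.

Suppose first that $J(f)\cap\C$ does not lie in a line. By
Theorem~\ref{thm:dense}, applied to the set of ordinary points in $U$, we can
choose $p$ so that $\lambda\notin\R$. Then \eqref{eqn:compare2} and ($*$) show
that either $\mu=\lambda$ and $b\omega'=a\omega$ for all $\omega$, or
$\mu=\bar\lambda$ and $b\omega'=\overline{a\omega}$ for all $\omega$. Replacing
$g$ by $z\mapsto\overline{g(\bar z)}$ and $h$ by $\bar h$ if necessary, we may
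assume the former.

Suppose instead that both Julia sets lie in lines. After affine conjugacies,
both lines are $\R$. Then $f$ and $g$ are real, and we may take $\Phi$ and
$\Psi$ real. So $a$, $b$, $\omega$, $\omega'$, $\lambda$ and $\mu$ are all
real. Again \eqref{eqn:compare2} and ($*$) give $\mu=\lambda$ and
$b\omega'=a\omega$.

In both cases $b\neq0$, and $\wt h(\zeta)=a\zeta/b$ on
$\bigcup_m\lambda^{-m}X_f$. By Lemma~\ref{lem:density}, this holds on
$\wt J_f$. After a linear change of variable in $\Psi$, the map $\wt h$ is the
identity. Then $\Omega_f=\Omega_g$, and Corollary~\ref{cor:extend} completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Since $\D$ is connected, it suffices to show that $f_t$ is affinely conjugate
to $f=f_{t_0}$ for all $t$ near a given parameter $t_0$. Choose an ordinary
repelling periodic point $p$ of $f$, and $\omega_0\in X$ with
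$a(\omega_0)\ne0$. On a small disk $T$ around $t_0$, the periodic point $p_t$,
its linearizing map $\Phi_t$, the homoclinic point $\omega_0(t)$ and the
number $a(\omega_0(t))\neq0$ depend holomorphically on $t$. The multiplier
$\lambda$ is constant. By a linear change of $\zeta$ that depends
holomorphically on $t$, we arrange that $a(\omega_0(t))=1$. The map
$(t,\zeta)\mapsto\Phi_t(\zeta)$ is holomorphic on the open set
$\{(t,\zeta):t\in T,\ \zeta\in\Omega_t\}$. Fix $t_1\in T$.

\begin{claim}
If $\omega\in X_{t_1}$, then $\Phi_t(\omega)=p_t$ for all $t$ near $t_1$.
\end{claim}

\begin{subproof}
By the implicit function theorem, $\omega$ continues to a point
$\omega(t)\in X_t$ for $t$ in a disk $T'$ around $t_1$. If $T'$ is small, then
the cycles of Lemma~\ref{lem:cycles} depend holomorphically on $t\in T'$ for
all large $m$. Their multipliers are constant, so $\kappa(\omega(t))$ is
constant by \eqref{eqn:multiplier}. This argument applies to every homoclinic
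point and at every parameter in $T$. So $\kappa(\omega_0(t))$ is constant, and
for all large $m$ the function $\kappa(\omega_0(t)*_m\omega(t))$ is defined and
constant on $T'$. Multiplying \eqref{eqn:key} by $\lambda^m$ and letting
$m\to\infty$, we conclude that $\omega(t)$ is constant.
\end{subproof}

Let $\phi_1,\phi_2$ be branches of $\Phi_{t_1}^{-1}$ on a disk $D\subset\C$
that intersects $J(f_{t_1})$. Suppose that $y\in D$ belongs to the set
$A_{nk}(p_{t_1})$ for $f_{t_1}$. Then
$\lambda^k\phi_i(y)\in X_{t_1}\cup\{0\}$. By the claim,
\[ f_t^{nk}\bigl(\Phi_t(\phi_i(y))\bigr)=p_t\qquad(i=1,2) \]
for $t$ near $t_1$. For such $t$, both points $\Phi_t(\phi_i(y))$ lie in a
neighborhood of $y$ on which $f_t^{nk}$ is injective, so they coincide. Thus
all derivatives of $\Phi_t\circ\phi_1-\Phi_t\circ\phi_2$ with respect to $t$
vanish at $(t_1,y)$. By Lemma~\ref{lem:density}, such points $y$ accumulate in
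$D$. Hence $\Phi_t\circ\phi_1=\Phi_t\circ\phi_2$ near $\{t_1\}\times D$. The
set of $(t,w)\in T\times D$ where both sides are defined is open, and each of
its fibers over $T$ is nonempty and connected. So this set is connected, and
the identity holds on all of it.

Since $t_1\in T$ was arbitrary, Proposition~\ref{prop:factor} applies in both
directions to $\Phi_{t_0}$ and $\Phi_t$ on $\Omega_{t_0}\cap\Omega_t$. So
$\Phi_t=M_t\circ\Phi_{t_0}$ for M\"obius transformations $M_t$. These depend
holomorphically on $t$, and $M_{t_0}$ is the identity. The maps
$g_t=M_t^{-1}\circ f_t\circ M_t$ satisfy $g_t^n=f^n$ wherever both sides are
defined.

Let $z$ be a repelling periodic point of $f$, of period $N$. For $t$ near
$t_0$, the point $z$ is fixed by $g_t^{nN}=f^{nN}$, and hence so is $g_t(z)$.
As $f(z)$ is an isolated fixed point of $f^{nN}$, we get $g_t(z)=f(z)$. So all
derivatives of $g_t$ with respect to $t$ vanish at $(t_0,z)$. Repelling
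periodic points accumulate at $p$, and therefore $g_t=f$ for $t\in T$. Finally,
$M_t(\infty)=\infty$, since $\infty$ is the only essential singularity of
either $f$ or $f_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
Suppose that $\Lambda(U)$ lies in a discrete ring, which we may assume to
contain $1$ (multiplication by $1$ is used only in the linear combination
$\delta_m$ below, which lies in the ring in any case). Choose an ordinary
repelling periodic point $p\in U$. For $\omega\in X$, write $c=c_\omega$ and
\[ Q_c(\zeta)=\frac1\zeta\left(\frac1{c'(\zeta)}-\frac1{c'(0)}\right). \]

\begin{claim}
For every $\omega\in X$, the function $c\cdot Q_c$ is constant.
\end{claim}

\begin{subproof}
The function $\xi=\zeta/c(\zeta)$ is a local coordinate at $0$, so we can
expand $1/c'(\zeta)=\sum_{j\ge0}r_j\xi^j$. At the point $\zeta_m$ of
Lemma~\ref{lem:cycles} we have $\xi=\lambda^{-m}$. Thus
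$\rho_m=\rho_f(z_m)=\sum_j r_jx_j^m$, where $x_j=\lambda^{1-j}$. For large $m$,
the numbers
\[ \delta_m=\rho_{m+2}-\rho_{m+1}-\lambda\rho_{m+1}+\lambda\rho_m
   =\sum_{j\ge2}r_j(x_j-1)(x_j-\lambda)\,(\lambda^{-m})^{j-1} \]
belong to the ring. They tend to $0$, so they eventually vanish. The
right-hand side is a convergent power series in $\lambda^{-m}$, whence $r_j=0$
for $j\ge2$. This means that $c\cdot Q_c=r_1$.
\end{subproof}

Fix $\omega\in X$, and let $c_m$ be the map associated with
$\omega*_m\omega$. By \eqref{eqn:concat}, $c_m/c_m(0)\to1$ and
$c_m'\to c'(0)\,c'$ uniformly near $0$. By the claim,
$(c_m/c_m(0))\cdot Q_{c_m}$ is constant. Its limit $Q_c/c'(0)$ is therefore
constant as well. Since $c\cdot Q_c$ is also constant, while $c$ is not, we
have $Q_c=0$. So $c$ is affine, which contradicts
Theorem~\ref{thm:nosymmetry}.
\end{proof}

\end{document}
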